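\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\wt}{\widetilde}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{Soficity of one-relator groups and of their actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every one-relator group is sofic, and that so are all of its
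probability measure preserving actions. The result extends to one-relator
products and to extensions with amenable kernel. The proof rests on a Rohlin
type theorem for locally indicable groups and on 2-cohomology vanishing in
ultraproducts.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that every group with a single defining relation is
sofic. More generally, every probability measure preserving action of such a
group is sofic.

Sofic groups were introduced by M.~Gromov \cite{Gr} and B.~Weiss \cite{We}.
N.~Brown asked whether all one-relator groups are sofic (see \cite{Pe}), and
there are several partial answers. Residual finiteness holds for one-relator
groups with torsion \cite{Wi}, for those with negative immersions \cite{Li},
and for almost all of those with at least three generators \cite{SS}. It fails
in general. J.~Bannon \cite{Ba} treated a one-relator group which is not even
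residually solvable. As far as we know, the general case has remained open, even
for the weaker property of hyperlinearity; our knowledge of the literature on
this question extends to 2025. Concerning actions, L.~P\u{a}unescu \cite{Pa}
introduced the class of groups all of whose actions are sofic. He showed that it
contains the amenable groups and is closed under amalgamation over amenable
subgroups. See also \cite{EL} for treeable equivalence relations.

Our method comes from the classification of actions on injective factors. In
\cite[\S 3.4]{MT}, T.~Masuda and R.~Tomatsu implement an approximately inner
action by unitaries in an ultraproduct. These unitaries fail to be a
representation by a 2-cocycle which commutes with the given algebra. A cohomology
vanishing theorem removes the cocycle, and a genuine representation results. This
scheme goes back to A.~Connes and A.~Ocneanu \cite{Oc}, and its relation to the
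Connes embedding problem was pointed out by S.~Popa \cite{Po}. In \cite{MT,Oc},
the cohomology vanishing depends on amenability.

We carry out the scheme for one-relator groups, with permutations in place of
unitaries. The new ingredient is a substitute for Rohlin towers. We do not ask
for a partition which is almost permuted by the group. We only ask that, outside
a small set, finitely many given group elements strictly lower the level. Such
partitions exist for a suitable model action of any locally indicable group.
After tensoring with the model action, the defining relation becomes a triangular
system of equations, which we solve level by level.

The group theory we need is due to C.~Weinbaum \cite{Wb}, S.~Brodski\u{\i}
\cite{Br} and J.~Howie \cite{Ho1,Ho2}. The idea of singling out an extremal
position in the relator by successive homomorphisms to $\Z$, or by an ordering,
is classical. It underlies Magnus' method and Howie's towers, and it is explicit
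in \cite{HW,LW}. Our Rohlin partitions are a measurable analogue of the
hypershallow graph sequences of \cite{CG}. We also recall an announcement by
A.~Poulin and K.~Wr\'obel on the cost of one-relator groups. We have not been
able to consult it, and it may contain a related cutting argument.

The sections are arranged as follows.

In \S\ref{sec:main}, we state the main theorems and their consequences.

In \S\ref{sec:pre}, we collect elementary facts on permutations in
ultraproducts.

In \S\ref{sec:Rohlin}, we prove the Rohlin type theorem and define the model
action.

In \S\ref{sec:coh}, we solve the defining relation and obtain the 2-cohomology
vanishing.

In \S\ref{sec:proof}, we construct the sofic approximations and the embeddings
of crossed products.

\section{Notations and main theorem}\label{sec:main}

The groups which act are countable, and $e$ denotes the neutral element. A
tracial von Neumann algebra $M$ carries a fixed faithful normal tracial state
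$\tau$, and all embeddings and actions preserve the traces. Von Neumann algebras
other than ultraproducts have separable preduals. We write $U(M)$ for the unitary
group and $\cR_0$ for the injective factor of type II$_1$. We fix a free
ultrafilter $\omega$ on $\N$.

\subsection{Sofic actions}
For a sequence $d=(d_k)_k$ of positive integers, let $\cM_d$ be the tracial
ultraproduct of the matrix algebras $M_{d_k}(\C)$. The diagonal matrices give a
subalgebra $\cD_d\subset\cM_d$, and the permutation matrices give a subgroup
$\cP_d\subset U(\cM_d)$. We identify probability measure preserving actions with
actions on abelian tracial von Neumann algebras.

\begin{defn}
Let $\alpha$ be an action of a group $G$ on an abelian tracial von Neumann
algebra $Q$.
\begin{enumerate}
\item An \emph{implementation} of $\alpha$ consists of an embedding
$Q\subset\cD_d$ for some $d$ and a homomorphism $\pi\colon G\to\cP_d$ such that
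$\Ad\pi(g)|_Q=\alpha_g$ for all $g\in G$.
\item The action $\alpha$ is \emph{sofic} if it has an implementation with
$\tau(x\pi(g))=0$ for all $x\in Q$ and $g\neq e$.
\item We denote by $\cS$ the class of groups all of whose actions on abelian
tracial von Neumann algebras are sofic.
\end{enumerate}
\end{defn}

The notions (2) and (3) are those of \cite{Pa}. A group is sofic if and only if
its trivial action on $\C$ is sofic. Thus every group in $\cS$ is sofic.

\subsection{One-relator products}
A \emph{one-relator group} is a group $F/\nc{w}$, where $F$ is a free group of
finite rank and $\nc{w}$ is the normal closure of $w\in F$. A group is
\emph{locally indicable} if each of its non-trivial finitely generated subgroups
maps onto $\Z$. Free groups are locally indicable.

Let $A$ and $B$ be groups, and let $w\in A*B$ be an element which is not
conjugate into $A$ or $B$. Then $\Gamma=(A*B)/\nc{w}$ is called a
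\emph{one-relator product} of $A$ and $B$. After conjugating $w$, we can write
\begin{equation}\label{eq:r}
w=r^n,\qquad r=c_1c_2\cdots c_m,
\end{equation}
where $n\geq1$, $r$ is not a proper power, $m\geq2$ is even, and the $c_i$ are
non-trivial elements taken alternately from the two factors.

We use the following known result. See \cite{Br,Ho1} for (1), and
\cite[Corollary 3.4, Theorem 4.2]{Ho2} for (2) and (3). For free groups $A$ and
$B$, these statements are due to Magnus, Weinbaum \cite{Wb} and Brodski\u{\i}
\cite{Br}, respectively.

\begin{thm}\label{thm:Howie}
Let $A$ and $B$ be locally indicable, and let $\Gamma=(A*B)/\nc{w}$ with $w$ as
in \eqref{eq:r}.
\begin{enumerate}
\item The natural maps $A\to\Gamma$ and $B\to\Gamma$ are injective.
\item No non-empty proper subword of $(c_1\cdots c_m)^n$ is trivial in $\Gamma$.
In particular, $r$ has order $n$ in $\Gamma$.
\item If $n=1$, then $\Gamma$ is locally indicable.
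\end{enumerate}
\end{thm}

\begin{rem}\label{rem:retract}
Every one-relator group $\Gamma=F/\nc{w}$ is a retract of a one-relator product
of two free groups of finite rank. Indeed, we may assume that $w$ is cyclically
reduced and non-trivial; if $w=e$, we add a generator and take it as the relator.
Choose a generator $a$ occurring in $w$, take a new generator $b$, and substitute
$ab$ for $a$. This is an automorphism of $F*\langle b\rangle$. It carries $w$ to
a cyclically reduced word $w'$ which involves both $a$ and $b$. Hence
$\Gamma*\Z\cong(F*\langle b\rangle)/\nc{w'}$ is a one-relator product.
\end{rem}

\subsection{Main theorem}

\begin{thm}\label{thm:main}
Every one-relator group $\Gamma$ belongs to $\cS$, and in particular is sofic.
The same is true of every group $\wt\Gamma$ which has an amenable normal subgroup
$K$ with $\wt\Gamma/K\cong\Gamma$.
\end{thm}

Known theorems on sofic groups now give the following.

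\begin{cor}
Let $\Gamma$ be a one-relator group.
\begin{enumerate}
\item The group von Neumann algebra of $\Gamma$ embeds into $\cR_0^\omega$.
\item L\"uck's determinant conjecture holds for $\Gamma$.
\item Gottschalk's surjunctivity conjecture holds for $\Gamma$.
\item Two Bernoulli shifts of $\Gamma$ over finite bases of different entropies
are not isomorphic.
\end{enumerate}
\end{cor}
\begin{proof}
These statements hold for all sofic groups. See \cite{ES} for (1) and (2),
\cite{Gr,We} for (3), and \cite{Bo} for (4).
\end{proof}

We deduce Theorem \ref{thm:main} from the following permanence property.

\begin{thm}\label{thm:product}
Let $\Gamma$ be a one-relator product of locally indicable groups $A$ and $B$.
\begin{enumerate}
\item If $A,B\in\cS$, then $\Gamma\in\cS$.
\item More generally, let $\wt\Gamma\to\Gamma$ be a surjection with amenable
kernel $K$, and let $\wt A$ and $\wt B$ be the preimages of $A$ and $B$. If
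$\wt A,\wt B\in\cS$, then $\wt\Gamma\in\cS$.
\end{enumerate}
\end{thm}

By Theorem \ref{thm:Howie} (3), statement (1) can be iterated as long as the
relators are not proper powers. It therefore also applies to groups with many
relators.

The same argument applies to non-commutative algebras. For a cocycle action
$(\alpha,u)$ of $\Gamma$ on $N$, the crossed product $N\rtimes_{\alpha,u}\Gamma$
is generated by $N$ and unitaries $\lambda_g$. They satisfy
$\Ad\lambda_g|_N=\alpha_g$, $\lambda_g\lambda_h=u_{g,h}\lambda_{gh}$, and
$\tau(x\lambda_g)=0$ for $x\in N$ and $g\neq e$.

\begin{thm}\label{thm:vN}
Let $\Gamma$ be a one-relator group. There is an action $\sigma$ of $\Gamma$ on
an abelian tracial von Neumann algebra $\cZ$ such that the following hold for
every cocycle action $(\alpha,u)$ of $\Gamma$ on a tracial von Neumann algebra
$N$.
\begin{enumerate}
\item The 2-cocycle $u$ is a coboundary in $(N\otimes\cZ)^\omega$. That is, there
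are unitaries $V_g\in(N\otimes\cZ)^\omega$ with
\[
V_g\,(\alpha_g\otimes\sigma_g)^\omega(V_h)\,u_{g,h}\,V_{gh}^*=1
\quad\mbox{for all }g,h\in\Gamma.
\]
\item If $N$ is injective, then $N\rtimes_{\alpha,u}\Gamma$ embeds into
$\cR_0^\omega$.
\end{enumerate}
\end{thm}

\section{Preliminaries}\label{sec:pre}

The facts in this section are known (see \cite{EL,Pa}). We include the short
proofs of those needed for the soficity of one-relator groups.

\subsection{Permutations in ultraproducts}
We begin with the index selection trick.

\begin{lem}\label{lem:index}
Let $(M,\mathcal{G})$ be $(\cM_d,\cP_d)$ or $(\cR_0^\omega,U(\cR_0^\omega))$. Let
$\Theta_i$, $i\in\N$, be non-commutative $*$-polynomials in one variable with
coefficients in $M$. Suppose that $v_j\in\mathcal{G}$ satisfy
$\lim_j\|\Theta_i(v_j)\|_2=0$ for every $i$. Then there is $v\in\mathcal{G}$ with
$\Theta_i(v)=0$ for every $i$.
\end{lem}
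\begin{proof}
Passing to a subsequence, we may assume $\|\Theta_i(v_j)\|_2<1/j$ for $i\leq j$.
Fix representing sequences for the coefficients, and represent $v_j$ by
permutations or unitaries $v_j(k)$. Choose decreasing sets $I_j\in\omega$,
$I_j\subset[j,\infty)$, such that the inequalities for $v_j$ hold in each
coordinate $k\in I_j$. Put $v(k)=v_j(k)$ for $k\in I_j\setminus I_{j+1}$, and
$v(k)=1$ for $k\notin I_1$. Then $v=(v(k))_k$ is a solution.
\end{proof}

\begin{lem}\label{lem:perm}
The following statements hold.
\begin{enumerate}
\item If $v,v'\in\cP_d$ commute with a projection $f\in\cD_d$, then
$vf+v'(1-f)\in\cP_d$.
\item Any two embeddings of an abelian tracial von Neumann algebra $Q$ into
$\cD_d$ are conjugate by an element of $\cP_d$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Represent $f$ by subsets $Y_k\subset\{1,\dots,d_k\}$. Apart from $o(d_k)$
points as $k\to\omega$, the permutation $v(k)$ maps $Y_k$ into itself, and
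$v'(k)$ maps the complement into itself. Together they define an injection on all
but $o(d_k)$ points. Any extension to a permutation represents $vf+v'(1-f)$.

(2) The two images of a finite partition of unity of $Q$ are represented by
partitions of $\{1,\dots,d_k\}$. The sizes of corresponding pieces differ by
$o(d_k)$. So the embeddings are conjugate by $\cP_d$ on each finite dimensional
subalgebra. Take an increasing sequence of such subalgebras generating $Q$, and
apply Lemma \ref{lem:index}.
\end{proof}

\begin{lem}\label{lem:free}
Let $Q$ be an abelian subalgebra of a tracial von Neumann algebra $M$. Suppose
that $y\in U(M)$ normalizes $Q$ and induces a free automorphism of $Q$. Then
$\tau(xy)=0$ for all $x\in Q'\cap M$.
\end{lem}
\begin{proof}
By freeness, there is a countable partition of unity $\{f_i\}\subset Q$ with
$f_iyf_i=0$. Hence $\tau(xy)=\sum_i\tau(f_ixyf_i)=\sum_i\tau(xf_iyf_i)=0$.
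\end{proof}

\subsection{Basic results on the class $\cS$}

\begin{lem}\label{lem:S}
The following statements hold.
\begin{enumerate}
\item A group belongs to $\cS$ if and only if each of its actions on an abelian
tracial von Neumann algebra has an implementation.
\item The class $\cS$ contains $\Z$, and it is closed under retracts and finite
free products.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Given an action $\alpha$, take an implementation of its tensor product with
the Bernoulli shift over $[0,1]$. The latter action is free. By Lemma
\ref{lem:free}, the implementation satisfies the trace condition, so $\alpha$ is
sofic. The converse is trivial.

(2) Let $\alpha$ be an automorphism of $Q$. If $d_k\to\infty$, then $\cD_d$ is
diffuse, so there is an embedding $\iota\colon Q\to\cD_d$. By Lemma
\ref{lem:perm} (2), $\iota$ and $\iota\circ\alpha$ are conjugate by $\cP_d$. Thus
$\Z\in\cS$.

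An action of a retract of $G$ extends to $G$, and an implementation of the
extension restricts to the retract.

Finally, let $A,B\in\cS$, and let $A*B$ act on $Q$. Take implementations of the
two restrictions, with sequences $(d_k)_k$ and $(d'_k)_k$. After amplification,
both have the sequence $(d_kd'_k)_k$. By Lemma \ref{lem:perm} (2), we may assume
that the two embeddings of $Q$ coincide. The two homomorphisms then define an
implementation for $A*B$.
\end{proof}

The next result is needed only for extensions with a non-trivial kernel $K$.

\begin{thm}[\cite{Pa}]\label{thm:Pa}
Amenable groups belong to $\cS$. If $G_1,G_2\in\cS$ have a common amenable
subgroup $K$, then $G_1*_KG_2\in\cS$.
\end{thm}

\section{Rohlin type theorem for locally indicable groups}\label{sec:Rohlin}

\subsection{Rohlin partitions}

\begin{thm}\label{thm:Rohlin}
Let $\Lambda$ be a locally indicable group, and $T\subset\Lambda$ a finite subset
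with at least two elements. Then there exist $t_*\in T$ and an action $\sigma^0$
of $\Lambda$ on an abelian tracial von Neumann algebra $\cZ_0$ with the following
property. For every $\varepsilon>0$, there is a finite partition of unity
$\{E_j\}_{j=0}^J\subset\cZ_0$ such that $\tau(E_0)<\varepsilon$ and
\[
E_j\leq\sigma^0_s(E_0+\cdots+E_{j-1})
\quad\mbox{for all }1\leq j\leq J,\ s\in t_*^{-1}T\setminus\{e\}.
\]
\end{thm}
\begin{proof}
\textbf{Step 1.} We choose $t_*$.

Put $T_1=T$. Suppose that $T_i$ is defined and has at least two elements. The
group $H_i$ generated by $T_i^{-1}T_i$ is non-trivial and finitely generated, so
there is a surjection $\varphi_i\colon H_i\to\Z$. For a fixed $t_0\in T_i$, the
function $t\mapsto\varphi_i(t_0^{-1}t)$ is not constant on $T_i$. Changing $t_0$
only adds a constant to it. Let $T_{i+1}\subsetneq T_i$ be the set where it
attains its minimum. This process ends with a singleton $T_{k+1}=\{t_*\}$.

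Set $S_i=t_*^{-1}T_i\setminus\{e\}$. Then $S_{k+1}=\emptyset$, and for
$1\leq i\leq k$ we have
\begin{equation}\label{eq:lex}
S_i\subset H_i,\qquad \varphi_i\geq0\mbox{ on }S_i,\qquad
S_{i+1}=\{s\in S_i\mid\varphi_i(s)=0\}.
\end{equation}

\textbf{Step 2.} We construct the action.

Let $\Z_2\supset\Z$ be the compact group of 2-adic integers. For $1\leq i\leq k$,
set
\[
X_i=\{\xi\colon\Lambda\to\Z_2\mid
\xi(gh)=\xi(g)+\varphi_i(h)\mbox{ for all }g\in\Lambda,\ h\in H_i\}.
\]
A point of $X_i$ is determined by its values on a transversal of $\Lambda/H_i$,
and these values are arbitrary. We give $X_i$ the probability measure for which
they are independent and Haar distributed. Since Haar measure is translation
invariant, this measure does not depend on the transversal. It is therefore
invariant under the action $(g\xi)(h)=\xi(g^{-1}h)$ of $\Lambda$.

Let $X=X_1\times\cdots\times X_k$ with the product measure and the diagonal
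action. Put $\cZ_0=L^\infty(X)$ and $\sigma^0_g(f)(x)=f(g^{-1}x)$. For
$x=(\xi_1,\dots,\xi_k)$, write $\theta_i(x)=\xi_i(e)$. Then $\theta_i$ is Haar
distributed, and
\begin{equation}\label{eq:theta}
\theta_i(s^{-1}x)=\theta_i(x)+\varphi_i(s)\quad\mbox{for all }s\in H_i.
\end{equation}

\textbf{Step 3.} We remove a small set.

We may assume $\varepsilon<1$. Let $b$ be the maximum of $\varphi_i(s)$ over
$1\leq i\leq k$ and $s\in S_i$. Take a power $\ell$ of $2$ with
$kb/\ell<\varepsilon$. Let $\bar\theta_i(x)\in\{0,\dots,\ell-1\}$ be the residue
of $\theta_i(x)$ modulo $\ell$, and set
\[
Y=\{x\in X\mid\bar\theta_i(x)<b\mbox{ for some }i\}.
\]
The measure of $Y$ is at most $kb/\ell<\varepsilon$.

By an \emph{$S_i$-path} we mean a finite sequence $x_1,\dots,x_p$ in
$X\setminus Y$ such that $x_{q+1}=s_q^{-1}x_q$ with $s_q\in S_i$ for
$1\leq q<p$.

\medskip
\noindent\textbf{Claim.} An $S_i$-path has at most $\ell^{k+1-i}$ terms.
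\medskip

We use downward induction on $i$. The case $i=k+1$ holds because $S_{k+1}$ is
empty. Let $i\leq k$. Along an $S_i$-path, $\bar\theta_i$ stays in
$\{b,\dots,\ell-1\}$. By \eqref{eq:theta}, each step adds
$\varphi_i(s_q)\in\{0,\dots,b\}$ modulo $\ell$. The sum never exceeds $\ell-1$,
since otherwise the next residue would be less than $b$. Hence $\bar\theta_i$ is
non-decreasing along the path. By \eqref{eq:lex}, it strictly increases whenever
$s_q\notin S_{i+1}$. So there are fewer than $\ell$ such steps, and they divide
the path into at most $\ell$ pieces, each of which is an $S_{i+1}$-path. This
proves the Claim.

\textbf{Step 4.} We define the partition.

Put $h(x)=0$ for $x\in Y$. For $x\notin Y$, let $h(x)$ be the largest number of
terms of an $S_1$-path starting at $x$. Then $h$ is measurable and
$h\leq J:=\ell^k$. If $x\notin Y$ and $s\in S_1$, then $h(s^{-1}x)<h(x)$. Indeed,
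either $s^{-1}x\in Y$, or we can put $x$ in front of a longest path starting at
$s^{-1}x$. Hence the characteristic functions $E_j$ of the sets $\{h=j\}$ have
the required properties.
\end{proof}

\subsection{Model action}\label{sec:model}
Let $\Gamma=(A*B)/\nc{r^n}$ be a one-relator product of locally indicable groups,
with $r$ as in \eqref{eq:r}. Extend $(c_i)_i$ periodically with period $m$, and
set
\[
p_0=e,\qquad p_i=c_1\cdots c_i\quad(i\geq1).
\]
We use the same letters for the images of these elements in quotient groups.

Consider the quotient $\Lambda=(A*B)/\nc{r}$ of $\Gamma$. By Theorem
\ref{thm:Howie}, it is locally indicable, and $p_0,\dots,p_{m-1}$ are distinct in
$\Lambda$. We apply Theorem \ref{thm:Rohlin} to
$T=\{p_0,\dots,p_{m-1}\}\subset\Lambda$, and obtain $t_*=p_i$ for some $i$.

Replacing $r$ by its cyclic permutation $c_{i+1}\cdots c_{i+m}$ changes neither
$\Gamma$ nor $\Lambda$, and it replaces $T$ by $p_i^{-1}T$. So we assume from now
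on that $t_*=e$. Exchanging the names of $A$ and $B$ if necessary, we also assume
that $c_i\in A$ for odd $i$ and $c_i\in B$ for even $i$.

Regard $\sigma^0$ as an action of $\Gamma$. Let $\sigma^1$ be the Bernoulli shift
of $\Gamma$ on $\cZ_1=L^\infty([0,1]^\Gamma)$. We call the action
$\sigma=\sigma^0\otimes\sigma^1$ on $\cZ=\cZ_0\otimes\cZ_1$ the \emph{model
action} of $\Gamma$. It is free.

\begin{lem}\label{lem:model}
For every $\varepsilon>0$, there exist a partition of unity
$\{E_j\}_{j=0}^J\subset\cZ$ and a projection $f\in\cZ$ such that
\begin{enumerate}
\renewcommand{\labelenumi}{(R\arabic{enumi})}
\item $\tau(E_0)<\varepsilon$ and $\sigma_r(E_0)=E_0$;
\item $E_j\leq\sigma_{p_i}(E_0+\cdots+E_{j-1})$ if $j\geq1$ and $m$ does not
divide $i$;
\item $f,\sigma_r(f),\dots,\sigma_r^{n-1}(f)$ form a partition of unity.
\end{enumerate}
\end{lem}
\begin{proof}
Take $\{E_j\}\subset\cZ_0$ from Theorem \ref{thm:Rohlin}. Since $r$ is trivial in
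$\Lambda$, (R1) holds. If $m$ does not divide $i$, the image of $p_i$ in
$\Lambda$ lies in $T\setminus\{e\}$, which gives (R2). The element $r$ has order
$n$ in $\Gamma$, and $\langle r\rangle$ acts freely on $\cZ_1$. A fundamental
domain gives $f$.
\end{proof}

\section{Cohomology vanishing}\label{sec:coh}

\subsection{Solving the defining relation}
We keep the notations of \S\ref{sec:model}. In this subsection, we are given a
tracial von Neumann algebra $M$ containing $\cZ$, a subgroup
$\cC\subset U(\cZ'\cap M)$, and unitaries $x_1,\dots,x_m,z\in M$. We put
$y=x_1\cdots x_m$ and assume the following:
\begin{enumerate}
\renewcommand{\labelenumi}{(A\arabic{enumi})}
\item $vq+v'(1-q)\in\cC$ for all $v,v'\in\cC$ and all projections $q\in\cZ$;
\item $x_i\cC x_i^*=\cC$ and $\Ad x_i|_{\cZ}=\sigma_{c_i}$ for all $i$;
\item $z$ commutes with $\cC$ and with $y$, and $y^nz^*\in\cC$.
\end{enumerate}
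For $v\in\cC$, we conjugate the letters coming from $A$ by $v$, and set
\[
y(v)=(vx_1v^*)\,x_2\,(vx_3v^*)\,x_4\cdots(vx_{m-1}v^*)\,x_m.
\]

\begin{thm}\label{thm:solve}
For every $\varepsilon>0$, there exists $v\in\cC$ such that
$\|y(v)^n-z\|_2<2\varepsilon^{1/2}$.
\end{thm}
\begin{proof}
Extend $(x_i)_i$ periodically, and put $y_i=x_1\cdots x_i$. Then $y_i$ normalizes
$\cC$, and $\Ad y_i|_{\cZ}=\sigma_{p_i}$. In the word $y(v)^n$, the letter
$x_{i+1}$ is preceded by $v^{(-1)^i}$ for $0\leq i\leq mn-1$. Moving all the
$x_i$ to the right, we obtain
\begin{equation}\label{eq:Phi}
y(v)^nz^*=v\,\Phi(v),\qquad
\Phi(v):=\Big(\prod_{i=1}^{mn-1}y_i\,v^{(-1)^i}y_i^*\Big)\,y^nz^*,
\end{equation}
where the product is taken in increasing order of $i$. By (A2) and (A3), we have
$\Phi(v)\in\cC$. In the same way, $y(v)\in\cC y$. Hence $y(v)$ commutes with $z$,
and $\Ad y(v)|_{\cZ}=\sigma_r$.

Take $\{E_j\}_{j=0}^J$ and $f$ as in Lemma \ref{lem:model}, and write
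$E_{<j}=E_0+\cdots+E_{j-1}$. We say that $v,v'\in\cC$ \emph{agree on} a
projection $q\in\cZ$ if $vq=v'q$. Since $\cC$ commutes with $\cZ$, this relation
is preserved under products and inverses.

\medskip
\noindent\textbf{Claim.} Let $j\geq1$. If $v,v'\in\cC$ agree on $1-f$ and on
$E_{<j}$, then $\Phi(v)$ and $\Phi(v')$ agree on $fE_j$.
\medskip

The elements $y_ivy_i^*$ and $y_iv'y_i^*$ agree on $\sigma_{p_i}(1-f)$ and on
$\sigma_{p_i}(E_{<j})$. If $m$ does not divide $i$, then
$\sigma_{p_i}(E_{<j})\geq E_j$ by (R2). If $i=km$ with $1\leq k\leq n-1$, then
$\sigma_{p_i}(1-f)=1-\sigma_r^k(f)\geq f$ by (R3). So the corresponding factors
in \eqref{eq:Phi} all agree on $fE_j$, and the Claim follows.

Now define $v_0=1$ and
\[
v_j=\Phi(v_{j-1})^*fE_j+v_{j-1}(1-fE_j)\quad\mbox{for }1\leq j\leq J.
\]
These elements belong to $\cC$ by (A1). Put $v=v_J$. The $j$-th step changes only
the part under $fE_j$. Thus $v$ agrees with $v_{j-1}$ on $1-f$ and on $E_{<j}$,
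and it agrees with $v_j$ on $fE_j$. By the Claim,
\[
v\Phi(v)fE_j=v_j\Phi(v_{j-1})fE_j=fE_j\quad\mbox{for }1\leq j\leq J.
\]
Summing over $j$, we see that $W:=y(v)^nz^*$ satisfies
\[
Wf(1-E_0)=f(1-E_0).
\]

The unitary $y(v)$ commutes with $W$ and implements $\sigma_r$. Conjugating by
its powers and using (R1), we get the same equality with $\sigma_r^k(f)$ in place
of $f$. By (R3), it follows that $W(1-E_0)=1-E_0$. Therefore
$\|W-1\|_2\leq2\tau(E_0)^{1/2}<2\varepsilon^{1/2}$.
\end{proof}

\subsection{Cocycle actions}
We apply Theorem \ref{thm:solve} first inside a crossed product.

\medskip
\noindent$\bullet$ \textit{Proof of Theorem \ref{thm:vN} (1).}

A cocycle action of a retract can be pulled back to the whole group, and both
conclusions of Theorem \ref{thm:vN} pass to subgroups. So by Remark
\ref{rem:retract}, we may assume that $\Gamma=F/\nc{r^n}$, where $F=A*B$ and $A$,
$B$ are free groups of finite rank. Let $\sigma$ be the model action, and put
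$M=(N\otimes\cZ)\rtimes_{\alpha\otimes\sigma,u}\Gamma$.

Write $\bar g\in\Gamma$ for the image of $g\in F$. Let $\pi\colon F\to U(M)$ be
the homomorphism with $\pi(a)=\lambda_{\bar a}$ for each free generator $a$. Set
$\cC=U(N\otimes\cZ)$. Then $\pi(g)\in\cC\lambda_{\bar g}$ for all $g\in F$, so
(A1), (A2) and (A3) hold for $x_i=\pi(c_i)$ and $z=1$. Applying Theorem
\ref{thm:solve} with $\varepsilon\to0$, we get a unitary
$v\in(N\otimes\cZ)^\omega$ such that $y(v)^n=1$ in $M^\omega$.

Define $\pi'\colon F\to U(M^\omega)$ by $\pi'=\Ad v\circ\pi$ on $A$ and
$\pi'=\pi$ on $B$. Then $\pi'(r^n)=y(v)^n=1$, so $\pi'$ is a representation of
$\Gamma$. It has the form $\pi'(g)=V_g\lambda_g$ with unitaries
$V_g\in(N\otimes\cZ)^\omega$. The equality $\pi'(g)\pi'(h)=\pi'(gh)$ is the
required identity.
\hfill$\Box$

\section{Proofs of the approximation theorems}\label{sec:proof}

\subsection{Sofic actions}
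We now take for $\cC$ a centralizer in $\cP_d$.

\medskip
\noindent$\bullet$ \textit{Proof of Theorem \ref{thm:product}.}

Statement (1) is the case $K=\{e\}$ of (2), and we prove them together. We use
the notations of \S\ref{sec:model}. Put $G=\wt A*_K\wt B$. Then $G\in\cS$, by
Lemma \ref{lem:S} if $K$ is trivial and by Theorem \ref{thm:Pa} in general.

\textbf{Step 1.} We describe the kernel $L$ of the natural surjection
$G\to\wt\Gamma$.

The subgroup $K$ is normal in $G$, and $G/K=A*B$. Since $K$ embeds into
$\wt\Gamma$, we have $K\cap L=\{e\}$. Hence $K$ and $L$ commute, and the quotient
map $G\to A*B$ carries $L$ isomorphically onto $\nc{r^n}$.

Lift each $c_i$ to an element $\tilde c_i$ of $\wt A$ or $\wt B$, and put
$\tilde r=\tilde c_1\cdots\tilde c_m\in G$. The image of $\tilde r^n$ in
$\wt\Gamma$ is an element $\kappa\in K$. Then $\tilde r^n\kappa^{-1}$ is the
element of $L$ lying over $r^n$, so it generates $L$ as a normal subgroup of $G$.
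The commutator of $\tilde r$ and $\kappa$ lies in $K\cap L$, so these two
elements commute.

\textbf{Step 2.} We implement a given action of $\wt\Gamma$ by a homomorphism of
$G$.

Let $\alpha$ be an action of $\wt\Gamma$ on an abelian tracial von Neumann
algebra $Q$. We regard $\alpha\otimes\sigma$ as an action of $G$ on
$Q\otimes\cZ$. Since $G\in\cS$, it has an implementation, consisting of an
embedding $Q\otimes\cZ\subset\cD_d$ and a homomorphism $\pi\colon G\to\cP_d$. Set
\begin{gather*}
\cC=\{v\in\cP_d\mid v\mbox{ commutes with }Q\otimes\cZ\mbox{ and }\pi(K)\},\\
x_i=\pi(\tilde c_i),\qquad z=\pi(\kappa).
\end{gather*}

We check the assumptions of Theorem \ref{thm:solve} for $M=\cM_d$. The group $K$
acts trivially on $\cZ$, so $\cZ$ commutes with $\pi(K)$. Thus (A1) follows from
Lemma \ref{lem:perm} (1). The group $\pi(G)$ normalizes $Q\otimes\cZ$ and
$\pi(K)$, which gives (A2). Finally, $L$ acts trivially on $Q\otimes\cZ$ and
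commutes with $K$, so $\pi(L)\subset\cC$. Together with Step 1, this gives (A3).

\textbf{Step 3.} We perturb $\pi$ so that it factors through $\wt\Gamma$.

The subgroup $\cC\subset\cP_d$ is defined by countably many commutation
relations. Hence Theorem \ref{thm:solve} and Lemma \ref{lem:index} give
$v\in\cC$ with $y(v)^n=z$. Since $v$ commutes with $\pi(K)$, there is a
homomorphism $\pi'\colon G\to\cP_d$ such that
\[
\pi'=\Ad v\circ\pi\mbox{ on }\wt A,\qquad\pi'=\pi\mbox{ on }\wt B.
\]
It still implements $\alpha$, because $v$ commutes with $Q$. Moreover,
$\pi'(\tilde r^n\kappa^{-1})=y(v)^nz^*=1$. By Step 1, $\pi'$ factors through
$\wt\Gamma$. Thus every action $\alpha$ of $\wt\Gamma$ has an implementation, and
$\wt\Gamma\in\cS$ by Lemma \ref{lem:S} (1).
\hfill$\Box$

\medskip
\noindent$\bullet$ \textit{Proof of Theorem \ref{thm:main}.}

By Remark \ref{rem:retract}, $\Gamma$ is a retract of a one-relator product
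$\Gamma'$ of free groups $A$ and $B$ of finite rank. These are locally indicable,
and they belong to $\cS$ by Lemma \ref{lem:S} (2). Theorem \ref{thm:product} (1)
gives $\Gamma'\in\cS$, and hence $\Gamma\in\cS$.

Next let $\wt\Gamma\to\Gamma$ be a surjection with amenable kernel $K$. Pull it
back along the retraction to an extension $\wt\Gamma'\to\Gamma'$ with kernel $K$.
Then $\wt\Gamma$ is a retract of $\wt\Gamma'$. The preimages of $A$ and $B$ are
semidirect products of $K$ with free groups. So each is an amalgam over $K$ of
finitely many amenable groups of the form $K\rtimes\Z$, and it belongs to $\cS$
by Theorem \ref{thm:Pa}. Theorem \ref{thm:product} (2) gives $\wt\Gamma'\in\cS$,
and hence $\wt\Gamma\in\cS$.
\hfill$\Box$

\subsection{Embeddings of crossed products}
We use the following result of \cite{BDJ}. If two tracial von Neumann algebras
embed into $\cR_0^\omega$, then so does their amalgamated free product over a
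common hyperfinite subalgebra. Recall also that injective tracial von Neumann
algebras are hyperfinite \cite{Co}.

\medskip
\noindent$\bullet$ \textit{Proof of Theorem \ref{thm:vN} (2).}

As in the proof of (1), let $\Gamma=F/\nc{r^n}$ with $F=A*B$ free. Let
$\lambda\colon F\to U(N\rtimes_{\alpha,u}\Gamma)$ be the homomorphism sending
each free generator $a$ to $\lambda_{\bar a}$. Then $\beta_g=\Ad\lambda(g)|_N$
defines an action of $F$ on $N$, and $\lambda(g)\in U(N)$ for $g\in\nc{r^n}$.

The crossed product $(N\otimes\cZ)\rtimes_{\beta\otimes\sigma}F$ is an
amalgamated free product over $N\otimes\cZ$ of finitely many injective algebras
of the form $(N\otimes\cZ)\rtimes\Z$. So we may regard it as a subalgebra of
$M=\cR_0^\omega$. Let $\pi(g)$, $g\in F$, be its canonical unitaries, and set
\[
\cC=U\big((N\otimes\cZ)'\cap M\big),\qquad x_i=\pi(c_i),\qquad
z=\lambda(r^n)\in N.
\]
Conditions (A1) and (A2) are clear. We have $\beta_r(z)=z$, and both $\pi(r^n)$
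and $z$ implement $\beta_{r^n}\otimes\mathrm{id}$ on $N\otimes\cZ$. Hence (A3)
holds. By Theorem \ref{thm:solve} and Lemma \ref{lem:index}, there is $v\in\cC$
with $y(v)^n=z$.

Define $\pi'=\Ad v\circ\pi$ on $A$ and $\pi'=\pi$ on $B$. Then $\pi'$ implements
$\beta\otimes\sigma$, and $\pi'(r^n)=\lambda(r^n)$. For $g\in F$, it follows that
\[
\pi'(gr^ng^{-1})=\beta_g(\lambda(r^n))=\lambda(gr^ng^{-1}).
\]
Thus $\pi'=\lambda$ on $\nc{r^n}$. If $g\notin\nc{r^n}$ and $x\in N$, then
$\tau(x\pi'(g))=0$ by Lemma \ref{lem:free}, since $\sigma$ is free. Consequently
\[
\tau(x\pi'(g))=\tau(x\lambda(g))\quad\mbox{for all }x\in N,\ g\in F.
\]
The two covariant representations of $(N,F,\beta)$ therefore induce the same
trace on the algebraic crossed product. Hence $x\lambda(g)\mapsto x\pi'(g)$
extends to an embedding of $N\rtimes_{\alpha,u}\Gamma$ into $\cR_0^\omega$.
\hfill$\Box$

\medskip
The proof of Theorem \ref{thm:product} needs implementations of the model action
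restricted to $A$ and to $B$. We do not know whether soficity of $A$ and $B$
alone provides them.

\begin{prob}
Is every one-relator product of two sofic locally indicable groups sofic?
\end{prob}

\end{document}
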